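# Tate's and Nagao's conjectures for fibered surfaces, via automorphy in partial weight one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wong proved a Nagao-type rank formula for fibered surfaces, assuming Tate's conjecture. We prove both statements unconditionally for two classes of surfaces, which contain fibrations of unbounded genus. They include the universal elliptic curve over every Fermat curve, a case Wong left open, and all surfaces $y^2=x^3+ax+b+t^N$. For the non-isotrivial elliptic surfaces among them we also prove Tate's conjecture for divisors on all fiber powers. The main step is a potential automorphy theorem in rank two with no regularity, parity or ordinarity hypothesis.

## 1. Introduction

Let $X$ be a smooth projective variety over a number field $k$. Let $L_2(X/k,s)$ be the $L$-function of $H^2$, with finitely many Euler factors omitted. We say that $X/k$ satisfies **(T)** if:

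* $NS(X/k)\otimes\mathbf Q_\ell\to H^2(X_{\bar k},\mathbf Q_\ell(1))^{G_k}$ is an isomorphism;
* $L_2(X/k,s)$ is meromorphic on $\mathbf C$, and its only zero or pole on $\operatorname{Re}s=2$ is a pole at $s=2$ of order $\operatorname{rank}NS(X/k)$.

Let $S\to C$ be a surface fibered over a curve, with geometrically connected fibers. Let $J$ be the Jacobian of the generic fiber and $B$ its Chow trace. Write $a_{\mathfrak p}$ for the trace of Frobenius on $H^1$. The generalized Nagao conjecture is

$$\lim_{x\to\infty}\frac1x\sum_{N\mathfrak p\le x}\Big(a_{\mathfrak p}(B)-\frac1{N\mathfrak p}\sum_{t\in C(\mathbf F_{\mathfrak p})}a_{\mathfrak p}(S_t)\Big)\log N\mathfrak p=\operatorname{rank}\,J(k(C))/B(k).\tag{N}$$

By partial summation it implies the residue form used by Wong.

### Previous results

Rosen and Silverman [RS] deduced (N) from (T) for elliptic surfaces. Wong [W, Theorem 1] deduced the residue form from Tate's conjecture in any genus, assuming $B=0$ and a condition on multiplicities. Hindry and Pacheco [HP] removed these two assumptions, and with Wazir [HPW] they treated higher dimensions. All these general results assume Tate's conjecture.

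Wong [W, Theorem 5] also treated Tate's conjecture for the elliptic modular surface over $X_0(M)$ and its fiber square. He singled out the universal elliptic curve over the Fermat curve as the next problem.

To my knowledge, every unconditional case of (N) comes from an existing automorphy theorem for the transcendental part of $H^2$. Examples are:

* rational elliptic surfaces [RS], surfaces of CM type and congruence modular surfaces;
* certain twist families [Kim], and surfaces governed by abelian surfaces [BCGP];
* the noncongruence towers of Li, Liu and Long [LLL], whose two-dimensional pieces have distinct Hodge–Tate weights.

For polarized systems of rank two, potential automorphy is known when the Hodge–Tate weights are distinct at every embedding [BLGGT], and in the Artin case [BT, PS]. The remaining case is *partial weight one*, where the weights are distinct at some embeddings and equal at others. Mudigonda [Mu, Table 1] lists an instance of it as open in December 2026.

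### New results

Let $k_0$ be a totally real field. A *diagonalizable group* means a finite product of group schemes $\mu_N$ over $k_0$. Let $T(X)$ be the quotient of $H^2(X_{\bar k},\overline{\mathbf Q}_\ell)$ by the span of all divisor classes.

**Theorem 1.** *Let $S/k_0$ be a smooth projective geometrically connected surface of one of the following types.*

*(I) A diagonalizable group acts on $S$, and every eigenspace $T(S)_\chi$ has dimension at most $2$. Moreover, for each $\chi$ there is a $j$ prime to the order of $\chi$ such that $T(S)_{\chi^j}$ has no Hodge component of type $(1,1)$.*

*(II) $S$ is birational to $(C_1\times C_2)/G$. Here $G_1,G_2$ are diagonalizable, $G\subset G_1\times G_2$, and $C_i\to\mathbf P^1$ is a smooth projective curve that is a $G_i$-torsor outside at most four geometric points.*

*Let $k\supset k_0$ be any totally real or CM field. Then:*

*(a) $S/k$ satisfies (T).*

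*(b) Formula (N) holds for every fibration of $S$ over $k$.*

*(c) If $S\to C$ is a non-isotrivial elliptic fibration with a section over $k$, then every smooth projective model of every fiber power $S\times_C\dots\times_CS$ satisfies (T).*

In §7 we check that the theorem applies to the following surfaces, for every $N\ge1$.

1. Wong's surface $y^2=x(x-u^N)(x+v^N)$ over the Fermat curve $u^N+v^N=1$.
2. The surfaces $y^m=P(x)+t^N$, where $P\in k_0[x]$ is nonconstant with at most three distinct roots, of any multiplicities. The genus of the fibers over the $t$-line is unbounded. In particular, Nagao's original conjecture holds for $y^2=x^3+ax+b+t^N$ for all $a,b\in\mathbf Q$.
3. Berger's surfaces $f(x)=t^Ng(y)$, when geometrically irreducible, where each of $f,g\in k_0(x)$ has a divisor supported on at most four geometric points.

The theorem does not remove Tate's conjecture for arbitrary surfaces. By [HP], that would amount to proving the conjecture on pole orders for all surfaces.

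The cohomology of these surfaces leads to systems of partial weight one, which Theorem 2 handles. Let $K$ be totally real or CM, with maximal totally real subfield $F$. Let $\mathcal R=(r_\lambda)$ be a rank two weakly compatible system of $G_K$ in the sense of [BLGGT, §5.1], with coefficient field in $\mathbf C$ and Frobenius polynomials $Q_u$. Call $\mathcal R$ *admissible of weight $w$* if:

* it is pure of weight $w$;
* at each good place $u$, the crystalline Frobenius also has characteristic polynomial $Q_u$;
* if $r_\lambda$ is irreducible, then for each complex conjugation $c\in G_F$ there is a perfect symmetric pairing with $\langle r_\lambda(g)x,r_\lambda(cgc)y\rangle=\epsilon(g)^{-w}\langle x,y\rangle$. Here $\epsilon$ is the cyclotomic character.

There is no condition on the Hodge–Tate weights.

**Theorem 2.** *Let $\mathcal R_1,\dots,\mathcal R_m$ be admissible. There is a totally real Galois extension $F'/F$ with the following property. If $F\subset F''\subset F'$, the extension $F'/F''$ is soluble, and $\mathcal R_i|_{G_{KF''}}$ is irreducible, then its Frobenius eigenvalues are almost everywhere the Satake parameters of a cuspidal automorphic representation of $\mathrm{GL}_2(\mathbf A_{KF''})$.*

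### Method

We approximate an irregular representation $p$-adically by regular ones, changing the weight only at the places of weight one. This uses the finiteness-and-dimension method of Khare–Wintenberger [KW]; compare [AC]. Following Buzzard–Taylor [BT], we combine the limits obtained from all orderings of the Frobenius eigenvalues. We prove that the result is classical by comparing pole orders, in the spirit of Gross's argument modulo $p$ [Gr].

The eigenvalues need only be distinct in characteristic zero, and no ordinarity is needed at the other places. Chebotarev's theorem therefore supplies a suitable $p$.

## 2. Conventions and quoted results

Frobenius elements are geometric and correspond to uniformizers. The character $\epsilon$ has Hodge–Tate weight $-1$. We fix $\overline{\mathbf Q}_p\cong\mathbf C$. We write $\mathcal O$ for the integers of a finite extension of $\mathbf Q_p$, enlarged when needed, and $\varpi$ for a uniformizer.

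If $p$ splits completely in a number field $L$, each place $u\mid p$ gives an embedding $\tau_u:L\to L_u=\mathbf Q_p\subset\mathbf C$. It also gives a discontinuous character
$$\theta_u(x)=x_u/\tau_u(x_\infty)$$
of $\mathbf A_L^\times/L^\times$.

"Polarized" includes "totally odd", as defined in [BLGGT, §2.1]. Let $p\ge7$ and let $L$ be a CM field with $\zeta_p\notin L$. Let $\bar r:G_L\to\mathrm{GL}_2(\overline{\mathbf F}_p)$ be polarized and irreducible on $G_{L(\zeta_p)}$. Assume it has a potentially diagonalizable automorphic polarized lift. We use the following results.

**(A1)** Every almost everywhere unramified polarized lift of $\bar r$ that is potentially diagonalizable with distinct Hodge–Tate weights is automorphic [BLGGT, Theorem 4.2.1].

**(A2)** Fix an algebraic multiplier and a finite set of places of $L^+$, split in $L$, containing those above $p$ and all ramification. At each of them fix an irreducible component of the generic fiber of the local lifting ring. Above $p$, take a potentially diagonalizable component of a potentially crystalline ring with distinct weights. Then the corresponding polarized global deformation ring is finite over $\mathcal O$ [BLGGT, Theorems 4.4.1 and 2.3.2].

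**(A3)** Automorphy of regular polarized representations ascends and descends along soluble CM or totally real extensions that preserve irreducibility [BLGGT, Lemma 2.2.2]. Local-global compatibility holds at all finite places [Ca].

Ordinary crystalline representations with distinct weights are potentially diagonalizable. So are crystalline representations of $G_{\mathbf Q_p}$ with weights in $[0,p-2]$ [BLGGT, Lemma 1.4.3].

## 3. A classicality criterion

Let $F\ne\mathbf Q$ be totally real and let $p$ be an odd prime that splits completely in $F$. Let $\Sigma$ be a set of places above $p$, and let $I$ be the group of ideals it generates. Let $N\ge4$ be prime to $p$.

For $\mathfrak c\in I$, let $Y_{\mathfrak c}/\mathcal O$ be the moduli scheme of $\mathfrak c$-polarized Hilbert–Blumenthal abelian schemes with $\mu_N$-level structure. Put $Y=\coprod_{\mathfrak c\in I}Y_{\mathfrak c}$. The Hodge bundle is a sum of line bundles $\bigoplus_{v\mid p}\omega_v$. A form of weight $\mathbf k=(k_v)$ is a section of $\omega^{\mathbf k}=\bigotimes\omega_v^{k_v}$. No parity condition is imposed.

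We recall three standard facts [Ra, Ka, GO, AG].

* Each $Y_{\mathfrak c}$ is smooth with geometrically irreducible fibers. By Koecher's principle and properness of toroidal compactifications, a compatible system of forms modulo all $\varpi^m$ comes from a form over $\mathcal O$.
* For $\mathfrak a,\mathfrak b\in I$, the Tate object $(\mathbf G_m\otimes\mathfrak d^{-1}\mathfrak a^{-1})/q(\mathfrak b)$ lies on $Y_{\mathfrak a\mathfrak b^{-1}}$, where $\mathfrak d$ is the different. Trivialize its $\omega_v=\mathfrak a\mathcal O_{F_v}\otimes\mathcal O$ by $p^{\operatorname{ord}_v\mathfrak a}$. A form $f$ then has $q$-expansions $\sum_{\xi\in\mathfrak{ab}}a_f(\xi;\mathfrak a,\mathfrak b)q^\xi$, and the $q$-expansion principle holds.
* The partial Hasse invariant $h_v$ is a section of $\omega_v^{p-1}$ modulo $p$ with all $q$-expansions equal to $1$. The divisors $H_v$ of the $h_v$ in the special fiber are smooth and meet transversally. The power $h_v^{p^n}$ lifts canonically modulo $p^{n+1}$.

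For $v\in\Sigma$, define operators after inverting $p$ by
$$T_vf(A)=p^{-1}\sum_{C\subset A[v],\ |C|=p}u^*f(A/C),\qquad D_vf(A)=p^{-k_v}u^*f(A/A[v]),$$
where $u$ is the quotient map. Evaluating on Tate objects gives, for $\xi\in\mathfrak{ab}$,
$$\begin{aligned}a_{T_vf}(\xi;\mathfrak a,\mathfrak b)&=a_f(\xi;\mathfrak a,\mathfrak bv^{-1})+p^{k_v-1}a_f(\xi;\mathfrak av,\mathfrak b),\\ a_{D_vf}(\xi;\mathfrak a,\mathfrak b)&=a_f(\xi;\mathfrak av,\mathfrak bv^{-1}).\end{aligned}\tag1$$

Put $e_n=(p-1)p^n$. Let $\mathbf k_n$ be obtained from $\mathbf k$ by adding $2e_n$ at each place of $\Sigma$.

**Proposition 3.** *Suppose $k_v=1$ for all $v\in\Sigma$. Let $g_n$ be forms of weight $\mathbf k_n$ on $Y$ over $\mathcal O$ whose coefficients converge uniformly to $a(\xi;\mathfrak a,\mathfrak b)$. Suppose that for each $v\in\Sigma$ there is $c_v\in\mathcal O$ with*
$$a(\xi;\mathfrak a,\mathfrak bv^{-1})+a(\xi;\mathfrak av,\mathfrak b)=c_v\,a(\xi;\mathfrak a,\mathfrak b)\qquad(\xi\in\mathfrak{ab}).\tag2$$
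*Then $a$ is the system of coefficients of a form of weight $\mathbf k$ on $Y$ over $\mathcal O$.*

*Proof.* For $n$ large in terms of $m$, put
$$f_m=g_n\prod_{v\in\Sigma}h_v^{-2p^n}\bmod\varpi^m.$$
This is a section of $\omega^{\mathbf k}$ away from $\bigcup_{v\in\Sigma}H_v$, with coefficients $a\bmod\varpi^m$. The $f_m$ are compatible. Since $Y\otimes\mathcal O/\varpi^m$ is Cohen–Macaulay, it suffices to show that $f_m$ is regular at the generic points of each $H_v$. Fix $v\in\Sigma$.

*Step 1: $T_v$ acts on polar parts.* Both projections of the correspondence defining $T_v$ are finite flat, because $A[v^\infty]$ has dimension one and height two. Over the formal $v$-ordinary locus we have $T_v=U+V$, where $V$ is the term from the canonical subgroup.

Both terms are integral. For $V$, the map $u^*$ on $\omega_v$ is divisible by $p$. For $U$, the trace is taken along a map that is purely inseparable of degree $p$ modulo $p$, so it is divisible by $p$. By (1) and (2), $T_vf_m=c_vf_m$.

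Let $M_{\mathfrak c}$ be the module of sections of $\omega^{\mathbf k}$ over the semilocal ring of $Y_{\mathfrak c}$ at the generic points of $H_v$. Let $M'_{\mathfrak c}$ be the stalk at the generic point of the special fiber. The quotient $Q_{\mathfrak c}=M'_{\mathfrak c}/M_{\mathfrak c}$ has no $\varpi$-torsion.

Isogenies preserve $H_v$, so $pT_v$ maps $M_{\mathfrak cv}$ into $M_{\mathfrak c}\cap pM'_{\mathfrak c}=pM_{\mathfrak c}$. Hence $T_v$ preserves $\prod M_{\mathfrak c}$ and acts on $Q=\prod Q_{\mathfrak c}$.

*Step 2: pole orders modulo $\varpi$.* Let $y=(y_{\mathfrak c})$ be a rational section on the special fiber. Suppose its pole orders along the components of $H_v$ are bounded, with maximum $b\ge1$.

Let $\phi$ be the partial Frobenius at $v$. It is finite and surjective, and $\phi^*H_v=pH_v$. On $\omega_v$, the map $p^{-1}u^*$ is the inverse of pullback by Verschiebung, that is, $h_v^{-1}$. On the other $\omega_{v'}$, the map $u^*$ is an isomorphism. Thus $Vy=h_v^{-1}\phi^*y$. This has a pole of order exactly $pb+1$ along some component of $H_v$.

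If $z$ is regular along $H_v$, then $Uz=T_vz-Vz$ has at most simple poles there. Moreover $U$ is linear along the finite map $\phi'(A)=\phi(A)\otimes v$, which preserves $H_v$. So if $h$ is a semilocal equation for $H_v$, then
$$h^b\,Uy=U\big((\phi'^*h)^b\,y\big),$$
and the argument of $U$ on the right is regular. Hence $Uy$ has poles of order at most $b+1$.

Since $pb+1>b+1$, the section $(T_v-c_v)y$ is not regular along $H_v$.

*Step 3.* Suppose some $f_m$ has nonzero image in $Q/\varpi^m$, and take $m$ minimal. That image is $\varpi^{m-1}y$ for a unique nonzero $y\in Q/\varpi$. Then $(T_v-c_v)y=0$. Also $y$ is killed by $h_v^{2p^n}$, so its pole orders are bounded. This contradicts Step 2. ∎

## 4. Regular weights of arbitrary parity

In §§4–5, $F$ is totally real and $p\ge7$ splits completely in $F$. We consider a continuous, totally odd, almost everywhere unramified $\rho:G_F\to\mathrm{GL}_2(\mathcal O)$ with the following properties.

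**(B1)** The image of $\bar\rho$ contains a conjugate of $\mathrm{SL}_2(\mathbf F_p)$.

**(B2)** There is a totally real field $F^\sharp$, obtained from $F$ by a tower of cyclic extensions, over which $\bar\rho$ has a modular lift of parallel weight two that is ordinary and crystalline above $p$.

**(B3)** For each $v\mid p$ there is a continuous character $\eta_v$ of $G_{F_v}$ such that $\sigma_v=\rho|_{G_{F_v}}\otimes\eta_v^{-1}$ is crystalline with weights $\{0,k_v-1\}$, where $k_v\ge1$.

Let $\Phi_v$ be the crystalline Frobenius of $\sigma_v$. Since $\mathrm{SL}_2(\mathbf F_p)$ is perfect, (B1) persists in towers of cyclic extensions.

The representation $\rho$ need not be Hodge–Tate. This is unavoidable when the $k_v$ have mixed parity, as explained in [Pa]. We compensate with a discontinuous idele class character.

**The character $\Theta$.** There is a homomorphism $\Theta:\mathbf A_F^\times/F^\times\to\mathbf C^\times$ that:

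* is trivial on an open subgroup of the unit ideles prime to $p\infty$;
* equals $\eta_v^{-1}$ on $\mathcal O_{F_v}^\times$ for $v\mid p$;
* equals $x^{(k_v-1)/2}$ on positive reals at the place $\tau_v$.

To see this, note that $\det\rho=\eta_v^2\epsilon^{1-k_v}$ on inertia at $v$. So the square of the prescribed value on a totally positive unit $x$ is $\prod_{v\mid p}\det\rho(x_v)^{-1}$. By reciprocity, the prescription is trivial on a finite index subgroup of the units. By Chevalley's theorem, it is trivial on a congruence subgroup of modulus prime to $p$. It then extends because $\mathbf C^\times$ is divisible.

Define local parameters by
$$\mathcal P_{\mathfrak q}=\mathrm{WD}(\rho|_{G_{F_{\mathfrak q}}})^{F\text{-ss}}\otimes\Theta_{\mathfrak q}\qquad(\mathfrak q\nmid p).$$
For $v\mid p$, let $\mathcal P_v$ be the unramified parameter with the eigenvalues of $(\Theta_v\eta_v)(p)\Phi_v$.

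We say that a cuspidal $\pi$ has *weight $\mathbf k$* if each $\pi_{\tau_v}$ is the discrete series, or its limit, of lowest weight $k_v$, with central character trivial on $\mathbf R_{>0}$.

**Proposition 4.** *If all $k_v\ge2$ and all $\sigma_v$ are potentially diagonalizable, there is a cuspidal $\pi$ on $\mathrm{GL}_2(\mathbf A_F)$ of weight $\mathbf k$ with parameter $\mathcal P_{\mathfrak q}$ at every finite place.*

*Proof.* Let $K/F$ be a CM quadratic extension, split above $p$ and not contained in $F^\sharp(\zeta_p)$. Choose a place $\tilde v$ above each $v\mid p$. By Weil's construction there is a Hecke character $\varphi$ of $K$ with component $(z/|z|)^{k_v-1}$ at $\tau_{\tilde v}$. The character
$$\psi=(\Theta\circ N_{K/F})\,\varphi\prod_v\theta_{\tilde v}^{k_v-1}$$
is trivial at infinity and $p$-adically continuous. It is therefore a character of $G_K$.

The representation $r=\rho|_{G_K}\otimes\psi$ is potentially diagonalizable. Its weights are $\{1-k_v,0\}$ at $\tilde v$ and $\{0,k_v-1\}$ at the conjugate place. It is polarized by the pairing $\det(x,\rho(c)y)$, which is symmetric because $\rho$ is odd.

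Twist the lift in (B2) by the Teichmüller lift of $\bar\psi$. This shows that (A1) applies to $r$ over $KF^\sharp$. By (A3), $r$ is automorphic over $K$.

Twisting by $\varphi^{-1}$ gives a cuspidal $\Pi_K$ whose parameters at all finite places are the restrictions of the $\mathcal P_{\mathfrak q}$. Its archimedean parameters are $(z/\bar z)^{\pm(k_v-1)/2}$. By strong multiplicity one, $\Pi_K$ is Galois invariant. So it has exactly two descents $\pi,\pi'$ to $F$, and both have weight $\mathbf k$.

We finish with the usual patching argument. Suppose $\pi$ has the wrong parameter at $\mathfrak q$ and $\pi'$ has the wrong parameter at $\mathfrak q'$. Choose a second such field $K_2\ne K$ in which $\mathfrak q$ and $\mathfrak q'$ split. Both descents of $\Pi_{K_2}$ are correct at $\mathfrak q$ and $\mathfrak q'$.

The base changes of $\Pi_K$ and $\Pi_{K_2}$ to $KK_2$ agree, and they are cuspidal by (B1). By the description of the fibers of quadratic base change, one descent of $\Pi_{K_2}$ is also a descent of $\Pi_K$. This is a contradiction. ∎

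**Fourier coefficients.** Now allow any $k_v\ge1$. Let $N$ be prime to $p$ and divisible by the primes away from $p$ at which $\rho$ or $\Theta$ ramifies. Define $\lambda_\rho$ by
$$\prod_{\mathfrak q\nmid N}L(\mathcal P_{\mathfrak q},s)=\sum_{\mathfrak m}\lambda_\rho(\mathfrak m)N\mathfrak m^{-s},$$
extended by zero to all other fractional ideals. Define $\lambda_\pi$ in the same way for automorphic $\pi$.

Write $s_e(g)=\operatorname{tr}\operatorname{Sym}^eg$, with $s_e=0$ for $e<0$. Put $\Theta_N=\prod_{\mathfrak q\mid N}\Theta_{\mathfrak q}$. For $\mathfrak b\in I$ and totally positive $\xi$ prime to $N$, set
$$a_\rho(\xi;\mathfrak b)=\Theta_N(\xi)^{-1}\prod_{\mathfrak q\nmid Np}s_{\operatorname{ord}_{\mathfrak q}\xi}(\rho(\mathrm{Frob}_{\mathfrak q}))\prod_{v\mid p}\eta_v(\xi)\,s_{\operatorname{ord}_v(\xi\mathfrak b^{-1})}(\Phi_v).\tag3$$
Set $a_\rho=0$ for other $\xi$. These numbers lie in $\mathcal O$. Since $\Theta(\xi)=1$,
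$$a_\rho(\xi;\mathfrak b)=\gamma(\mathfrak b)\,\lambda_\rho(\xi\mathfrak b^{-1})\prod_v\tau_v(\xi)^{(k_v-1)/2},\tag4$$
where $\gamma$ is the character of $I$ with $\gamma(v)=(\Theta_v\eta_v)(p)$.

We use the standard dictionary between adelic and classical Hilbert modular forms [Sm, §2; Ka, Ch. I]. Let $\pi$ be cuspidal of weight $\mathbf k$, and suppose $\operatorname{cond}(\pi)\prod_{\mathfrak q\mid N}\mathfrak q^2$ divides $N$. The newform of $\pi$, with its Euler factors at $N$ removed, gives a form $f$ on $Y_{\mathbf C}$. It is an eigenform for all $T_v$ and $D_v$, and
$$a_f(\xi;\mathcal O_F,\mathfrak b)=\lambda_\pi(\xi\mathfrak b^{-1})\prod_v\tau_v(\xi)^{(k_v-1)/2}.$$
Rescaling the components of $Y$ by a character of $I$ preserves the eigenform property.

In the situation of Proposition 4, we thus obtain an eigenform with $a_f(\xi;\mathcal O_F,\mathfrak b)=a_\rho(\xi;\mathfrak b)$. Apply (1) with $\xi=1$, $\mathfrak a=\mathcal O_F$ and $\mathfrak b=\mathcal O_F,\,v^{-1}$. This shows that the $T_v$-eigenvalue is $\operatorname{tr}\Phi_v$ and the $D_v$-eigenvalue is $\delta(v)=p^{1-k_v}\det\Phi_v$. Extending $\delta$ multiplicatively, we get
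$$a_f(\xi;\mathfrak a,\mathfrak b)=\delta(\mathfrak a)\,a_\rho(\xi;\mathfrak{ab}).\tag5$$
By the $q$-expansion principle, $f$ is defined over $\mathcal O$.

## 5. Modularity lifting in partial weight one

**Theorem 5.** *Let $\rho$ satisfy (B1)–(B3), with all $k_v\le p-1$ and some $k_v\ge2$. Suppose that $\Phi_v$ has distinct eigenvalues whenever $k_v=1$; they may be congruent modulo $\varpi$. Then there is a cuspidal $\pi$ on $\mathrm{GL}_2(\mathbf A_F)$ with parameter $\mathcal P_{\mathfrak q}$ for almost all $\mathfrak q$.*

*Proof.* Put $\Sigma=\{v:k_v=1\}$. By Proposition 4 we may assume $\Sigma\ne\emptyset$. Then $d=[F:\mathbf Q]>1$ and $\mathbf k$ is not parallel.

For $v\in\Sigma$ the representation $\sigma_v$ is unramified. Order its Frobenius eigenvalues as $\alpha_v,\beta_v$. Let $\Omega$ be the set of places dividing $p$ or ramified in $\rho$. All deformations below have determinant $\det\rho$, and $R_v^\square$ denotes the local framed lifting ring.

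*Step 1: the local ring at $v\in\Sigma$.* We use the flag construction of Kisin and Geraghty [Ger]. Let $\Lambda'_v$ be the deformation ring of the unramified character with Frobenius value $\bar\alpha_v$. Restriction to inertia makes it a power series ring in one variable over $\Lambda_v=\mathcal O[[1+p\mathbf Z_p]]$.

Inside $\mathbf P^1$ over $R_v^\square\hat\otimes\Lambda'_v$, let $\mathcal G_v$ be the scheme of lines on which the universal lift, twisted by $\eta_v^{-1}$, acts by the universal character. Let $\operatorname{Spec}B_v$ be its scheme-theoretic image. The values of the universal character are roots of characteristic polynomials, so $B_v$ is finite over $R_v^\square$.

At a closed point of $\mathcal G_v$, the ratio $\bar\chi$ of the two diagonal characters is unramified. In particular $\bar\chi\ne\bar\epsilon$. Hence $H^2(G_{\mathbf Q_p},\bar\chi)=0$ and $\dim Z^1(G_{\mathbf Q_p},\bar\chi)=2$. The completed local ring is therefore formally smooth over $\Lambda_v$ of relative dimension four: one for the line, one for the unramified part of the character, and two for the cocycle.

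So $\mathcal G_v$ is regular of dimension six and flat over $\Lambda_v$. On the dense open set where the inertial character is nontrivial, the two diagonal characters differ and the line is unique. Thus $\mathcal G_v\to\operatorname{Spec}B_v$ is proper and birational. It follows that:

(i) $B_v$ is $\mathcal O$-flat and equidimensional of relative dimension five;

(ii) for each $\kappa:\Lambda_v\to\mathcal O$, the characteristic zero points are dense in $\operatorname{Spec}(B_v\otimes_\kappa\mathcal O)$.

For (ii), note that this space is the image of the $\mathcal O$-flat scheme $\mathcal G_v\otimes_\kappa\mathcal O$.

*Step 2: a dimension bound.* For $v\mid p$ outside $\Sigma$, let $B_v$ be the Fontaine–Laffaille lifting ring of weights $\{0,k_v-1\}$, twisted by $\eta_v$. It has relative dimension four. For $v\in\Omega$ prime to $p$, let $B_v$ be the maximal reduced $\mathcal O$-flat quotient of $R_v^\square$. It is equidimensional of relative dimension three. See [Gee, §3] for both facts.

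Let $R$ be the deformation ring of $\bar\rho$ unramified outside $\Omega$. Choose a universal lift specializing to $\rho$, and put
$$\mathbf R=R\,\hat\otimes_{\hat\bigotimes R_v^\square}\ \hat{\bigotimes}_{v\in\Omega}B_v,\qquad\Lambda=\hat{\bigotimes}_{v\in\Sigma}\Lambda_v.$$

Since $\bar\rho$ is totally odd and $H^0(G_F,\operatorname{ad}^0\bar\rho(1))=0$, the global ring framed at $\Omega$ has a presentation over $\hat\bigotimes R_v^\square$ in which generators minus relations equals $|\Omega|-1-d$ [Gee, §3; KW, §4]. Removing the framings imposes $4|\Omega|-1$ equations. So every irreducible component of $\operatorname{Spec}\mathbf R$ has dimension at least
$$(1+3|\Omega|+d+|\Sigma|)+(|\Omega|-1-d)-(4|\Omega|-1)=1+|\Sigma|=\dim\Lambda.$$

*Step 3: $\mathbf R$ is finite over $\Lambda$.* Let $\kappa_n:\Lambda\to\mathcal O$ be given by $x\mapsto x^{e_n}$ at each $v\in\Sigma$. A characteristic zero point of $B_v$ over $\kappa_n$, twisted by $(\eta_v\epsilon^{e_n})^{-1}$, has the form
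$$\begin{pmatrix}\mathrm{unr}(\alpha')&*\\0&\epsilon^{-2e_n}\mathrm{unr}(\beta')\end{pmatrix},\qquad\alpha'\beta'=\alpha_v\beta_v.\tag6$$
This is ordinary, and it is crystalline because $2e_n\ge2$. So characteristic zero points of $\mathbf R$ over $\kappa_n$ satisfy the hypotheses of Proposition 4. They have weight $\mathbf k_n$, twisting characters $\eta_v\epsilon^{e_n}$ for $v\in\Sigma$, and global character $\Theta\prod_{v\in\Sigma}\theta_v^{-e_n}$.

Take $n=0$, and choose $K$ and $\psi$ for these data as in the proof of Proposition 4. Choose a soluble CM extension $L$ of $KF^\sharp$ with $\zeta_p\notin L$, such that all places above $\Omega$ and the ramification of $\psi$ and $K/F$ split over $L^+$.

Let $D$ be an integral domain quotient of $\mathbf R/\mathfrak m_\Lambda$, with representation $\rho_D$. By (ii) and the choice of the other $B_v$, each map $R_v^\square\to D$ factors through an $\mathcal O$-flat domain. Above $p$, the characteristic zero points of that domain are, after twisting, potentially diagonalizable of the fixed regular weight.

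Therefore $\rho_D|_{G_L}\otimes\psi$ is a point of one of the finite $\mathcal O$-algebras in (A2). As $D$ has characteristic $p$, it follows that $\rho_D$ has finite image. Its traces thus lie in a finite field. Traces topologically generate $R$, and $\mathbf R$ is finite over $R$, so $D$ is finite. Hence $\mathbf R/\mathfrak m_\Lambda$ is Artinian, and $\mathbf R$ is finite over $\Lambda$.

*Step 4: regular approximations.* The representation $\rho$, with its $\alpha_v$-eigenlines, defines a point $x:\mathbf R\to\mathcal O$. It lies over the trivial character $\kappa_\infty=\lim\kappa_n$. Let $\operatorname{Spec}Z$ be an irreducible component through $x$. By Steps 2 and 3, $Z$ is a domain that is finite over $\Lambda$ and contains $\Lambda$.

Choose $z\in Z$ vanishing at $x$ and at no other $\overline{\mathbf Q}_p$-point over $\kappa_\infty$. Since $\Lambda$ is normal, $\Lambda[z]=\Lambda[X]/(P)$ with $P$ monic. The constant term of $P$ vanishes at $\kappa_\infty$, so $\kappa_n(P)$ has a root $z_n$ with $z_n\to0$. By lying over, there are points $x_n$ of $Z$ above $\kappa_n$ with $x_n(z)=z_n$.

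These points have bounded degree, so after enlarging $\mathcal O$ they all lie in the compact space of $\mathcal O$-points. Every limit point lies over $\kappa_\infty$ and kills $z$. Hence $x_n\to x$.

We obtain representations $\rho_n$ converging uniformly to $\rho$. For $v\in\Sigma$, (6) shows that the eigenvalues of $\Phi_{n,v}$ tend to $\alpha_v$ and $0$. It also shows that $\delta(v)=\alpha_v\beta_v$ for every $n$. For $v\notin\Sigma$, the characteristic polynomial of $\Phi_{n,v}$ tends to that of $\Phi_v$, by Fontaine–Laffaille theory modulo $\varpi^m$.

*Step 5: a classical form.* The conductors of the $\rho_n$ away from $p$ are bounded, since the action of wild inertia is determined by $\bar\rho$. So one level $N$ serves for all $n$. By §4 we get forms $f_n$ of weight $\mathbf k_n$ with coefficients (5).

Each $s_e$ is an integer polynomial in the trace and determinant. By (3), the coefficients of $f_n$ therefore converge uniformly to
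$$\delta(\mathfrak a)\,c(\xi)\prod_{v\in\Sigma}\alpha_v^{\operatorname{ord}_v(\xi/\mathfrak{ab})}\qquad(\xi\in\mathfrak{ab}).$$
Here $c(\xi)$ is the product of the remaining factors in (3) for $\rho$. Neither $c$ nor $\delta$ depends on the orderings of the pairs $\alpha_v,\beta_v$.

Carry out this construction for all $2^{|\Sigma|}$ orderings. Take the linear combination of the resulting forms prescribed by
$$s_e(\Phi_v)=\frac{\alpha_v\cdot\alpha_v^e-\beta_v\cdot\beta_v^e}{\alpha_v-\beta_v}.$$
The denominators do not depend on $n$. We obtain forms $g_n$ whose coefficients converge uniformly to $\delta(\mathfrak a)a_\rho(\xi;\mathfrak{ab})$. In particular, $g_n$ is integral for large $n$.

The recursion $s_{e+1}+\alpha_v\beta_vs_{e-1}=(\alpha_v+\beta_v)s_e$ gives (2). By Proposition 3 and (4), the series
$$f=\sum_{\xi\gg0}\lambda_\rho(\xi\mathcal O_F)\prod_v\tau_v(\xi)^{(k_v-1)/2}\,q^\xi$$
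is a holomorphic form of weight $\mathbf k$ on a congruence subgroup of $\mathrm{SL}_2(F)$. It is cuspidal because $\mathbf k$ is not parallel.

*Step 6: an automorphic representation.* By Chevalley's theorem, for sufficiently divisible $N'$ every unit congruent to $1$ modulo $N'$ is the square of a totally positive unit congruent to $1$ modulo $N$. So $f$ is invariant under a principal congruence subgroup of $\mathrm{GL}_2^+(\mathcal O_F)$, of some level $N'$.

Extend $f$ by zero on the other components to an adelic cusp form of level $N'$. Decompose this form among finitely many cuspidal representations $\pi_j$. Comparing Whittaker coefficients gives constants $b_j$ with
$$\sum_jb_j\lambda_{\pi_j}(\mathfrak m)=\frac1{|\mathrm{Cl}|}\sum_{\chi\in\widehat{\mathrm{Cl}}}\chi(\mathfrak m)\lambda_\rho(\mathfrak m)\qquad((\mathfrak m,N')=1),$$
where $\mathrm{Cl}$ is the narrow ray class group modulo $N'$.

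Discard finitely many more primes. Then any two of these multiplicative functions either coincide or differ at powers of infinitely many primes. Distinct functions in such a collection are linearly independent. This is Artin's argument: evaluate a shortest relation at $\mathfrak m\mathfrak q^e$ with $\mathfrak m$ prime to $\mathfrak q$, and eliminate one term.

The function $\lambda_\rho$ has a positive coefficient on the right. Hence it equals some $\lambda_{\pi_j}$ away from finitely many primes. ∎

## 6. Potential automorphy

The next lemma follows Taylor's method. It uses Snowden's device [Sn, §8] for keeping $p$ split.

**Lemma 6.** *Let $F$ be totally real, and let $p\ge7$ with $p\equiv1\pmod4$. Let $\bar\rho_i:G_F\to\mathrm{GL}_2(\mathbf F)$ be finitely many totally odd representations over a finite field of characteristic $p$. There is a totally real Galois extension $F'/F$, split above $p$, such that each $\bar\rho_i|_{G_{F'}}$ has the same image as $\bar\rho_i$ and satisfies (B2).*

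*Proof.* Choose an abelian totally real $F_1/F$ over which all $\det\bar\rho_i^\vee$ equal $\bar\epsilon$. Choose a totally real field $M$, unramified at $p$, with a prime $\mathfrak p$ of residue field $\mathbf F$.

Let $E_0$ be the curve $y^2=x^3-x$, and put $A_0=E_0\otimes\mathcal O_M$. Choose a large prime $\ell\equiv1\pmod4$, split in $M$, such that $E_0[\ell]$ is absolutely irreducible over $F_1(\zeta_\ell)$. Fix $\mathfrak l\mid\ell$ in $M$. Note that $A_0$ has good ordinary reduction at $p$ and $\ell$.

Let $X_i/F_1$ classify $\mathcal O_M$-abelian varieties $A$, polarized like $A_0$, with symplectic isomorphisms $A[\mathfrak p]\cong\bar\rho_i^\vee$ and $A[\mathfrak l]\cong A_0[\mathfrak l]$. It is a twist of a Hilbert modular variety, and is smooth and geometrically connected. By oddness, $A_0$ gives a point of $X_i$ at every real place.

By [CHT, Lemma 4.1.2], there is a soluble totally real $F_2/F_1$, linearly disjoint from $F_1(E_0[\ell])$, that trivializes $A_0[\mathfrak p]$ and all $\bar\rho_i$ locally above $p\ell$. At those places, the points of $X_i$ with good ordinary reduction form a nonempty open set.

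Apply Moret-Bailly's theorem [HSBT, Proposition 2.1] to $\prod_i\operatorname{Res}_{F_2/F}(X_i)_{F_2}$ with these open sets. It gives a Galois extension $F'/F$, split above $p\ell\infty$, and linearly disjoint from the compositum of $F_2(E_0[\ell])$ and the fields cut out by the $\bar\rho_i$. It also gives points $A_i\in X_i(F^\sharp)$, where $F^\sharp=F_2F'$, with good ordinary reduction above $p\ell$.

The CM curve $E_0$ is modular over $F^\sharp$. Apply (A1) and (A3) at $\ell$, over an auxiliary CM quadratic extension. They show that each $A_i$ is modular. Its $\mathfrak p$-adic cohomology is the lift required in (B2). ∎

**Proof of Theorem 2.** By [ACC, Lemmas 7.1.1–7.1.3], a rank two system is one of the following:

* a sum of algebraic Hecke characters;
* induced from an algebraic Hecke character;
* Artin up to twist;
* strongly irreducible.

In the last case, the residual images contain a conjugate of $\mathrm{SL}_2(\mathbf F_p)$ for a density one set of primes $p$. The first two cases are classical.

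In the remaining cases, the projective image of $r=r_\lambda$ has trivial centralizer. Write the pairing attached to $c$ as $\det(x,jy)$. Symmetry means $\operatorname{tr}j=0$, so $j$ is a nontrivial involution in $\mathrm{PGL}_2$. Equivariance gives $j\,r(cgc)\,j^{-1}=r(g)$ in $\mathrm{PGL}_2$.

So the projectivization of $r$ extends uniquely to $G_F$, and the extension sends $c$ to $j$. By Tate's lifting theorem (see [Pa]), it lifts to an almost everywhere unramified $\rho$. This $\rho$ is totally odd, and $r=\rho|_{G_K}\otimes\psi$ for a character $\psi$.

If the projective image is finite, we may take $\rho$ to be an Artin representation. It is then automorphic over every totally real extension of $F$, by Langlands–Tunnell and [PS]. The character $\psi$ is algebraic, so base change and twisting finish this case.

It remains to treat the strongly irreducible systems simultaneously. The Zariski closure of the image of each contains $\mathrm{SL}_2$. This has two consequences.

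First, the places $u$ where $Q_u$ has a repeated root have density zero, by Chebotarev's theorem.

Second, the Hodge–Tate weights are distinct at some embedding. Otherwise, at every good place $u$, the ratio of the roots of $Q_u$ would be a unit at all finite primes. At the residue characteristic this uses crystalline compatibility. By purity and Kronecker's theorem, the ratio would be a root of unity of bounded order. By Chebotarev's theorem, this is impossible when the closure contains $\mathrm{SL}_2$.

We can therefore choose a large prime $p$, split completely in $K(\sqrt{-1})$, such that for each of these systems:

* the residual image contains a conjugate of $\mathrm{SL}_2(\mathbf F_p)$;
* all places $u\mid p$ are good, and each $Q_u$ has distinct roots.

Use the $p$-adic members singled out by $\overline{\mathbf Q}_p\cong\mathbf C$. The associated $\rho$ satisfy (B1) and (B3). Take $F'$ from Lemma 6. If $F'/F''$ is soluble, then $\rho|_{G_{F''}}$ satisfies every hypothesis of Theorem 5. We obtain $\Theta$ and $\pi$ over $F''$.

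At a place $u\mid v\mid p$ of $KF''$, both $\sigma_v$ and $r=\sigma_v\otimes\eta_v\psi_u$ are crystalline. Hence $\eta_v\psi_u(x)=x^{-n_u}$ on units, for some integer $n_u$. It follows that
$$\varphi=\psi\cdot(\Theta\circ N_{KF''/F''})^{-1}\prod_{u\mid p}\theta_u^{n_u}$$
is a continuous complex Hecke character. The base change of $\pi$ to $KF''$, twisted by $\varphi$, has the required Satake parameters. It is cuspidal by (B1). ∎

Call a representation $W$ of $G_k$ that is pure of weight zero **good** if its partial $L$-function is meromorphic on $\mathbf C$ and $(s-1)^{m(W)}L(W,s)$ is holomorphic and nonzero on $\operatorname{Re}s\ge1$. Here $m(W)$ is the multiplicity of the trivial representation in $W^{\rm ss}$. Goodness passes to sums and differences in the Grothendieck group, and to inductions. Artin representations are good.

**Corollary 7.** *Let $\mathcal R_1,\mathcal R_2$ be systems over $K$, each either admissible or pure of rank one, whose weights sum to $2$. Then $W=\mathcal R_1\otimes\mathcal R_2(1)$ is good.*

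*Proof.* Take $F'$ from Theorem 2. By Brauer's theorem for $\mathrm{Gal}(KF'/K)$, the class of $W$ is an integer combination of inductions of representations $W|_{G_{KF''}}\otimes\chi$. Here $F'/F''$ is soluble and $\chi$ has finite order.

The $L$-function of each of these is a product of Rankin–Selberg $L$-functions $L(\Pi_1\times\Pi_2,s)$ of unitary cuspidal representations of $\mathrm{GL}_1$ or $\mathrm{GL}_2$. By Jacquet–Shalika and Shahidi [JS, Sha], such a function is meromorphic and has no zeros on $\operatorname{Re}s\ge1$. Its only poles there are simple poles at the points $1+it$ with $\Pi_1^\vee\cong\Pi_2\otimes|\cdot|^{it}$.

The central characters are algebraic up to real powers of the norm, so a pole forces $t=0$. By Chebotarev's theorem and strong multiplicity one, the poles at $s=1$ count the trivial constituents. ∎

## 7. Proof of Theorem 1

For a dense open $X^\circ\subset X$, Deligne's theory of weights identifies $T(X)$ with $W_2H^2(X^\circ)$ modulo divisor classes. Hence $T$ is a birational invariant, and it takes finite quotients to invariants.

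The representation $H^2(X)(1)$ is an extension of $T(X)(1)$ by the Artin representation $NS(X_{\bar k})\otimes\overline{\mathbf Q}_\ell$. So (T) follows from the statement
$$T(X)(1)\text{ is good, and }m(T(X)(1))=0.\tag{$*$}$$

**Admissibility.** Let $H$ be $T(S)$ in case (I), or $H^1(C_i)$ in case (II). Its weight $w$ is $2$ or $1$ respectively. We identify $T(S)$ with the orthogonal complement of the divisor classes.

Let $K$ be a totally real or CM field containing $k$ and the values of $\chi$. The eigenspace $H_\chi$ is cut out by an algebraic correspondence over $K$. By Deligne's purity theorem, Katz–Messing [KM] and the $p$-adic comparison theorems, it gives a pure weakly compatible system with the required crystalline compatibility.

A complex conjugation $c\in G_{k_0}$ inverts roots of unity, so it maps $H_\chi$ to $H_{\chi^{-1}}$. Thus $\langle x,y\rangle=x\cup cy$ is a perfect pairing on $H_\chi$ with the required equivariance. It is symmetric, because
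$$y\cup cx=(-1)^w\,cy\cup x=x\cup cy.$$
So every two-dimensional $H_\chi$ is admissible.

**Part (a), case (I).** The representation $T(S)$ of $G_k$ is a sum of inductions of eigenspaces $T(S)_\chi$ from the fields $k(\chi)$. These fields are totally real or CM. Corollary 7, with $\mathcal R_2$ trivial, shows that $T(S)(1)$ is good.

Suppose $\epsilon^{-1}$ is a constituent of $T(S)_\chi$. Then $Nu$ is a root of $Q_u$ for almost all $u$. Conjugating coefficients, the same holds for every $T(S)_{\chi^j}$ with $j$ prime to the order of $\chi$.

Since the dimension is at most two, Brauer–Nesbitt shows that $\epsilon^{-1}$ is a constituent of each $T(S)_{\chi^j}$. Each then has Hodge–Tate weight $1$ at every embedding, and hence a $(1,1)$-component. This contradicts the hypothesis, and proves $(*)$.

**Part (a), case (II).** Each $H^1(C_i)_\chi$ is the parabolic cohomology of a rank one local system on $\mathbf P^1$ minus at most four points. It therefore has dimension at most two.

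The representation $(H^1(C_1)\otimes H^1(C_2))^G(1)$ is a sum of inductions of tensor products covered by Corollary 7, so it is good. It differs from $T(S)(1)=T(C_1\times C_2)^G(1)$ by an Artin representation. By Faltings's theorems, $T(C_1\times C_2)(1)$ is semisimple and has no invariants. This proves $(*)$.

**Part (b).** We follow [RS, W, HP]. Let $\mathrm{Triv}\subset H^2(S)(1)$ be the span of a multisection and the components of the fibers. Count the points of $S(\mathbf F_{\mathfrak p})$ fiber by fiber, and also by the Lefschetz formula with $H^1(S)\cong H^1(C)\oplus H^1(B)$. This gives
$$a_{\mathfrak p}(B)-\frac1{N\mathfrak p}\sum_ta_{\mathfrak p}(S_t)=\operatorname{tr}\big(\mathrm{Frob}_{\mathfrak p}\mid H^2(S)(1)/\mathrm{Triv}\big)+O(N\mathfrak p^{-1/2}).$$

The representation on the right is good by $(*)$. By $(*)$ and the Shioda–Tate formula [HP], it contains the trivial representation with multiplicity $\operatorname{rank}J(k(C))/B(k)$. The Wiener–Ikehara theorem now gives (N).

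**Part (c).** Let $X$ be a model of the $n$-th fiber power. Choose an affine open $U\subset C$ over which $S$ is smooth, and let $X^\circ$ be the fiber power over $U$. Let $\mathcal V$ be the local system of $H^1$ of the fibers of $S$. The Leray spectral sequence gives
$$0\to H^1(U,\mathcal V)^{\oplus n}\to H^2(X^\circ)\to H^0\big(U,\textstyle\bigwedge^2(\mathcal V^{\oplus n})\big)\to0.$$

The monodromy of $\mathcal V$ is Zariski dense in $\mathrm{SL}_2$. So the last term has dimension $n(n+1)/2$, and it is spanned by the pullbacks of the zero section under the maps $\mathrm{pr}_i$ and $\mathrm{pr}_i-\mathrm{pr}_j$. Hence $\sum\mathrm{pr}_i^*:T(S)^{\oplus n}\to T(X)$ is surjective.

Restriction to the $n$ coordinate axes is a left inverse, since $H^2(U)=0$. Thus $T(X)\cong T(S)^{\oplus n}$, and $(*)$ for $S$ implies $(*)$ for $X$. ∎

### The examples

**1.** Wong's surface is the pullback of $y^2=x(x-t)(x+1-t)$ along $t=u^N$. This map is a $\mu_N^2$-torsor over $U_0=\mathbf P^1\smallsetminus\{0,1,\infty\}$.

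By the Leray sequence, $T(S)_\chi$ is a subquotient of $H^1(U_0,\mathcal V\otimes\mathcal L_\chi)$, where $\mathcal L_\chi$ has rank one. This space has dimension two, because $U_0$ has Euler characteristic $-1$ and $\mathcal V$ is irreducible.

The open Fermat curve is étale over $U_0=Y(2)$, so $S$ is an elliptic modular surface in Shioda's sense. By [Sd], its geometric Picard number equals $h^{1,1}$. So $T(S)$ has no $(1,1)$-part, and $S$ is of type (I).

Irregular weights do occur here. The holomorphic two-forms in an eigenspace are $t^{a-1}(1-t)^{b-1}P(t)\,dt\wedge dx/y$, where $a,b\in(0,1]\cap\frac1N\mathbf Z$ and $a+b+\deg P<3/2$. When $a+b<1/2$, the whole eigenspace has type $(2,0)$. Such eigenspaces exist for every $N\ge5$.

**2.** For $y^m=P(x)+t^N$, take $C_1:z^{mN}=P(x)$ and $C_2:u^m=1+w^N$. These are covers of $\mathbf P^1$ with groups $\mu_{mN}$ and $\mu_m\times\mu_N$, branched over at most four and three points respectively. The substitution $y=uz^N$, $t=wz^m$ identifies the surface birationally with $(C_1\times C_2)/\mu_{mN}$. So it is of type (II).

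**3.** For $f(x)=t^Ng(y)$, take $C_1:z^N=f(x)$ and $C_2:w^N=g(y)$, with $t=z/w$ and the diagonal action of $\mu_N$. This is again of type (II).
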